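\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,enumerate,hyperref}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\P{\mathbb P}\def\E{\mathbb E}\def\pa{\partial}\def\O{\mathcal O}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Zr}{Z^{\mathrm{ref}}}
\newcommand{\ar}{a^{\mathrm{ref}}}
\newcommand{\Za}{Z^{\mathrm{app}}}
\newcommand{\Sc}{\mathcal S}\newcommand{\Vc}{\mathcal V}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}

\title[Fat tails for defocusing NLS]{Fat tails for the defocusing cubic NLS equation with Gaussian data}
\author{Claude}
\date{Autonomous unpublished manuscript}

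\begin{document}

\begin{abstract}
We prove that the defocusing cubic NLS equation on $\T^2$ and $\T^3$ turns smooth Gaussian data into fields with non-Gaussian, fat tails. In two dimensions, as the size $\lambda$ of the data tends to infinity, every limit law of $u(T/\lambda,x)/\lambda$ has tails that lie between two power laws. For data of fixed size, the maximum of $|u|$ over a time interval $[0,T]$ exceeds a large level $z$ with probability at least $\exp(-z^\theta)$, for every $\theta>4(\sqrt2-1)\approx1.657$. The extreme waves are created by the implosion of a vortex.
\end{abstract}

\maketitle

\section{Introduction}

A Gaussian wave field stays Gaussian under linear evolution, so a wave of height $z$ appears with probability about $e^{-cz^2}$. Experiments and simulations indicate that nonlinear waves can violate this law once they carry enough energy. Dematteis, Grafke, Onorato and Vanden-Eijnden \cite{DGV,DGOV} proposed to quantify the effect through large deviations: one looks for the least unlikely initial datum that evolves into an extreme wave.

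Grande \cite{Grande} proved that nonlinear focusing does make extreme waves more likely for the beating NLS equation with two random modes. In that model the constant $c$ decreases, but the exponent remains quadratic in $z$. He left open the problem of finding any nonlinear dispersive equation under which a Gaussian measure converges to a non-Gaussian measure with fat tails.

In this paper we show that such tails arise for the cubic NLS equation in dimensions two and three, and that they do so for the \emph{defocusing} sign. This equation is globally well-posed and has a coercive energy. Its plane waves are stable, and no integrable structure is available. It is commonly expected to suppress extreme events, because its kurtosis tends to fall below the Gaussian value \cite{OPERS}. We find that in the strongly nonlinear limit on $\T^2$ the kurtosis is indeed at most Gaussian, while all sufficiently high moments are infinite.

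\subsection{Statement of results}

Let $d\in\{2,3\}$ and $\T^d=(\R/2\pi\Z)^d$. For $\lambda>0$, let $u_\lambda$ solve
\begin{equation}\label{eq:nls}
\begin{cases}
i\pa_tu+\frac12\Delta u=|u|^2u,\quad x\in\T^d,\\
u(0,x)=\lambda\,G(x),\qquad G(x)=\sum_{n\in\Z^d}\sigma_n\,g_n\,e^{in\cdot x}.
\end{cases}
\end{equation}
The $g_n$ are independent standard complex Gaussian variables. We assume that $\sigma_n>0$ and that $\sigma_n$ decays faster than every power of $|n|$, and we set $\sigma^2=\sum\sigma_n^2$. Exponential and Gaussian spectra are included. Almost surely $G$ is smooth, and \eqref{eq:nls} has a unique global smooth solution \cite{Bourgain}. By translation invariance, the law of $u_\lambda(t,x)$ does not depend on $x$.

Our first theorem concerns large data, observed at the time scale $1/\lambda$ on which sound crosses the torus. Let
\[
\delta_*=\frac{\sqrt2-1}{2}.
\]

\begin{thm}\label{thm:power}
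Let $d=2$, $T>0$ and $\delta\in(0,\delta_*)$. There exist $c,C,\lambda_0>0$ such that
\begin{equation}\label{eq:power}
c\,K^{-C}\le\P\big(|u_\lambda(T/\lambda,x)|\ge K\lambda\big)\le C\,K^{-4}\qquad\text{for all }\lambda\ge\lambda_0,\quad 1\le K\le\lambda^\delta .
\end{equation}
The laws of $u_\lambda(T/\lambda,x)/\lambda$ are tight as $\lambda\to\infty$. Every limit law $\nu$ has second moment $\sigma^2$ and fourth moment at most $2\sigma^4$, and
\begin{equation}\label{eq:limit}
c\,K^{-C}\le\nu\big(\{y\in\C:|y|\ge K\}\big)\le C\,K^{-4}\qquad\text{for all }K\ge1 .
\end{equation}
For $d=3$ and any $\epsilon>0$, the same statements hold with the lower bound $c\exp(-CK^\epsilon)$.
\end{thm}

Our second theorem shows that sub-Gaussian bounds fail for data of any fixed size.

\begin{thm}\label{thm:fixed}
Let $d\in\{2,3\}$. Fix $\lambda>0$, $T>0$ and $\theta>4(\sqrt2-1)$. For all sufficiently large $z$,
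\begin{equation}\label{eq:fixed}
\P\Big(\sup_{[0,T]\times\T^d}|u_\lambda|\ge z\Big)\ge\frac1T\int_0^T\P\big(|u_\lambda(t,x)|\ge z\big)\,dt\ge\exp(-z^\theta).
\end{equation}
If $d=2$, then also $\P(|u_\lambda(t,x)|\ge z)\le C\exp(-cz^{2/3})$ for all $t\in\R$ and $z>0$.
\end{thm}

\begin{rk}
The function $\lambda^{-1}u_\lambda(t/\lambda^2,x/\lambda)$ solves the same equation on the torus of period $2\pi\lambda$, with datum $G(x/\lambda)$. Thus Theorem \ref{thm:power} also describes a field of unit amplitude and narrow spectrum at the long time $T\lambda$.
\end{rk}

\begin{rk}
Both lower bounds come from Proposition \ref{prop:tail}, which also covers small data. For $\delta<\delta_*$, large $z$ and $t=z^{-1/(1+\delta)}$, it gives
\[
\liminf_{\lambda\to0}\lambda^2\log\P\big(|u_\lambda(t,x)|\ge z\big)\ge-Cz^{2/(1+\delta)} .
\]
The cost of an extreme wave in the sense of \cite{DGV} is therefore subquadratic in its height. The proof uses $\sigma_n>0$ for only finitely many $n$, so band-limited data with enough modes are allowed.
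\end{rk}

\begin{rk}
The deterministic input is Theorem \ref{thm:det}. It implies that for each $\delta<\delta_*$ there is a trigonometric polynomial $F$ such that the solution with datum $AF$ reaches amplitude $cA^{1+\delta}$ for all large $A$. Hence there is no estimate $\sup_{0\le t\le1}\norm{u(t)}_{L^\infty}\le C\norm{u(0)}$, whichever norm is used on the right.
\end{rk}

\begin{rk}
The limit in Theorem \ref{thm:power} is the strongly nonlinear one, and we do not prove that it is unique. We make no claim about convergence to an invariant measure as $t\to\infty$, which is the strongest form of the conjecture recalled in \cite{Grande}. In \eqref{eq:fixed} the waves we construct occur at times that tend to zero as $z\to\infty$. We do not know whether any of the exponents is optimal.
\end{rk}

\subsection{Some background literature}

Large deviations principles for extreme waves have been proved for the weakly nonlinear cubic NLS equation on $\T$ \cite{GGKS}, for gravity water waves \cite{BGMS} and for KdV \cite{BG}. In each case the rate function is the Gaussian one of the initial datum. The rate function in \cite{Grande} differs from the initial one and is still quadratic. Xu and Li \cite{XL} used Akhmediev breathers to show that the initial rate function can fail, at a fixed threshold, for the focusing equation with quasi-periodic data. At the other extreme, \cite{OAI} obtains blow-up with positive probability for a supercritical defocusing equation on $\T^{12}$. We know of no earlier published proof that a globally well-posed dispersive equation produces power-law or stretched exponential tails of the amplitude from Gaussian data.

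Our mechanism is an implosion of the compressible Euler equations. Smooth implosions were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1}, who also used them to produce blow-up for supercritical defocusing NLS \cite{MRRS2}. See \cite{CGSS} for non-radial perturbations and \cite{CSV} for stable non-isentropic implosions. The self-similar profiles of \cite{MRRS1} have nonzero velocity. In the NLS equation this means rapid oscillations, which are very unlikely under a smooth Gaussian measure. We need an implosion that starts \emph{from rest}.

Kidder \cite{Kidder} found explicit imploding solutions that start from rest, but they are unbounded in space. Luong, Ramsey, Bertozzi and Baty \cite{LRBB}, and the same authors with Spitzer \cite{LSRBB}, cut off such data continuously by a constant. They find that a rarefaction suppresses the implosion in one dimension, and they obtain implosions in higher dimensions. Our reference datum is a smoothing of a datum of this kind. We do not use their results: we need a $C^\infty$ flow, with bounds on all derivatives up to the singular time and with stability under non-radial perturbations.

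Several tools are borrowed. The hydrodynamic formulation is Grenier's \cite{Grenier}. The projective change of variables for gas dynamics appears in work of Serre \cite{Serre}, and the study of normalized gradients of Riemann invariants goes back to Lax \cite{Lax}. Damping by singular weights is a familiar device in the stability theory of blow-up, see for instance \cite{CH}.

\subsection{Strategy of proof}

\subsubsection{An imploding vortex}
A solution of amplitude $A\gg1$ obeys, after rescaling, a semiclassical NLS equation with parameter $h\sim1/A$. Its limit is the Euler system with density $|u|^2$ and zero initial velocity. Near an isotropic vortex, $u\approx x_1+ix_2$, the density is a paraboloid and the fluid falls toward the zero as in Kidder's solution. We flatten the paraboloid at distance one and prove that no shock forms before the implosion time $1$. At time $1-\tau$ the amplitude is of order $\tau^{b-1}$ at distance $\tau^b$ from the vortex, where $b$ is slightly larger than $(2+\sqrt2)/4$.

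\subsubsection{Stability and dispersion}
The imploding front moves inward slightly faster than sound. As a result, perturbations that vanish to high order at the vortex are damped, and the implosion is stable under finitely many conditions on the Taylor coefficients of the datum. Dispersion can be neglected as long as $h\ll\tau^{2b-1}$. This allows an amplification by any factor $K\le h^{-\delta}$, $\delta<\delta_*$.

\subsubsection{Gaussian estimates}
To obtain the factor $K$, the finitely many conditions must hold up to an error $K^{-C}$. This has polynomial probability, which explains \eqref{eq:power}. Reaching the amplitude $A$ costs a further factor $\exp(-CA^2/\lambda^2)$, and the choice $z=A^{1+\delta}$ leads to \eqref{eq:fixed}.

\subsection{Outline}
Section \ref{sec:hydro} introduces the hydrodynamic form of the equation and states the deterministic theorem. Section \ref{sec:tails} deduces Theorems \ref{thm:power} and \ref{thm:fixed} from it. Section \ref{sec:flow} constructs the imploding flow. Section \ref{sec:expansion} proves its stability, adds the dispersive corrections and completes the proof.

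\subsection{Notation}
We write $a\lesssim b$ or $a=\O(b)$ if $|a|\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. We set $\T_R^d=(\R/2\pi R\Z)^d$ and regard functions on $\T_R^2$ as functions on $\T_R^3$ that do not depend on $x_3$. Polar coordinates in the plane are $(r,\varphi)$, with radial unit vector $e_r$. Repeated spatial indices are summed, and $p=1/\sqrt2$ throughout.

\section{Hydrodynamic form and approximate dynamics}\label{sec:hydro}

If $u(t,x)=A\,\psi(ARt,Rx)$ and $h=R/A$, then $u$ solves the equation in \eqref{eq:nls} if and only if
\begin{equation}\label{eq:semi}
ih\,\pa_t\psi+\tfrac{h^2}2\Delta\psi=|\psi|^2\psi,\qquad x\in\T_R^d .
\end{equation}
Following \cite{Grenier}, consider the system for $Z=(a,v)\in\C\times\R^d$ given by
\begin{equation}\label{eq:gren}
\pa_tZ+B(Z,Z)=h\,DZ,\qquad Z(0)=(\psi(0),0),
\end{equation}
where $DZ=(\frac i2\Delta a,0)$ and
\[
B(Z,Z')=A_j(Z)\pa_jZ'=\Big(v\cdot\nabla a'+\tfrac12a\dv v',\ \ v\cdot\nabla v'+2\re(\bar a\nabla a')\Big).
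\]
A smooth solution has $v=\nabla S$, where $\pa_tS=-\frac12|v|^2-|a|^2$ and $S(0)=0$, and then $ae^{iS/h}$ solves \eqref{eq:semi}. Therefore $|\psi|=|a|$. For $h=0$, the pair $(|a|^2,v)$ solves the isentropic Euler equations with adiabatic exponent $2$.

We use the inner product $\langle Z,Z'\rangle=4\re(\bar aa')+v\cdot v'$ and its norm $|Z|$. The operator $D$ is skew-adjoint in $L^2$. Each $A_j(Z)$ is symmetric and linear in $Z$, and for unit vectors $\xi$,
\begin{equation}\label{eq:speed}
v\cdot\xi-|a|\le\xi_jA_j(Z)\le v\cdot\xi+|a| .
\end{equation}
Hence the classical theory of symmetric hyperbolic systems applies \cite{Kato,Majda,Grenier}. Smooth data give a unique smooth local solution, which continues as long as $Z$ and $\nabla Z$ stay bounded. For $h=0$, the propagation speeds are bounded by \eqref{eq:speed}.

\begin{thm}\label{thm:det}
Let $d\in\{2,3\}$ and $\delta\in(0,\delta_*)$. There exist $R,K_0,C_0\ge1$, an integer $N$, a number $\varepsilon>0$ and a function $\ar_0\in C^\infty(\T_R^2)$ with the following property. Let
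\[
\Sc=\big\{a_0\in C^\infty(\T_R^2):\ \norm{a_0-\ar_0}_{C^N}\le\varepsilon,\quad\pa^\beta(a_0-\ar_0)(0)=0\text{ for }|\beta|<N\big\}.
\]
For each $K\ge K_0$ there is a time $t_K\in[\frac12,1)$ such that, whenever $0<h\le K^{-1/\delta}$ and $\psi$ is a smooth solution to \eqref{eq:semi} with $\norm{\psi(0)-a_0}_{H^3(\T_R^d)}\le K^{-C_0}$ for some $a_0\in\Sc$, we have
\[
\operatorname{meas}\big\{x\in\T_R^d:|\psi(t_K,x)|\ge K\big\}\ge K^{-C_0}.
\]
\end{thm}

The proof occupies Sections \ref{sec:flow} and \ref{sec:expansion}.

\section{Tail estimates}\label{sec:tails}

\begin{prop}\label{prop:tail}
Let $\delta\in(0,\delta_*)$, $T>0$ and $\epsilon>0$. There exist $t_0,c,C>0$ such that for all $0<t\le t_0$, $0<\lambda\le T/t$ and $1\le K\le t^{-\delta}$,
\[
\P\Big(|u_\lambda(t,x)|\ge\frac Kt\Big)\ge c\,\exp\Big(-\frac{C}{\lambda^2t^2}\Big)\times
\begin{cases}K^{-C}&\text{if }d=2,\\ \exp(-CK^\epsilon)&\text{if }d=3.\end{cases}
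\]
\end{prop}

\begin{proof}
{\bf Step 1. Rescaling.} Apply Theorem \ref{thm:det} with some $\delta'\in(\delta,\delta_*)$. Set $K'=\max(2R,K_0)K$ and $A=t_{K'}/(Rt)$. Then $AK'\ge K/t$, and $h=R/A\le2R^2t\le(K')^{-1/\delta'}$ if $t_0$ is small. The rescaled datum is $\psi(0)=\mu\widetilde G$, where $\widetilde G=G(\cdot/R)$ and $\mu=\lambda/A$. Note that
\[
R\lambda t\le\mu\le\mu_0:=2RT .
\]
By translation invariance, $\P(|u_\lambda(t,x)|\ge K/t)$ is the expected fraction of the torus on which $|u_\lambda(t,\cdot)|\ge K/t$. It therefore suffices to bound from below the probability that $\mu\widetilde G$ lies within $H^3$-distance $\rho:=(K')^{-C_0}$ of $\Sc$.

{\bf Step 2. A shift.} Let $\Pi\phi=(\pa^\beta\phi(0))_{|\beta|<N}$. Trigonometric polynomials are dense in $C^N(\T_R^2)$, so $\Pi$ maps them onto its finite-dimensional range. After approximating $\ar_0$ and correcting the Taylor coefficients, we obtain a trigonometric polynomial $f=\sum f_ne^{in\cdot x/R}\in\Sc$ with $\norm{f-\ar_0}_{C^N}\le\varepsilon/2$. Define
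\[
\Vc=\begin{cases}\{\phi\in C^\infty:\norm\phi_{C^N}\le\varepsilon/4,\ |\Pi\phi|\le c_0\rho\}&\text{if }d=2,\\
\{\phi\in C^\infty:\norm\phi_{H^3}\le\rho\}&\text{if }d=3.\end{cases}
\]
If $c_0$ is small, every element of $f+\Vc$ is within distance $\rho$ of $\Sc$. For $d=2$, this follows by subtracting from $\phi$ its Taylor polynomial multiplied by a fixed cutoff. The set $\Vc$ is convex and symmetric. The Cameron--Martin formula and Jensen's inequality give
\[
\P(\mu\widetilde G\in f+\Vc)\ge\exp\Big(-\mu^{-2}\sum_n\frac{|f_n|^2}{\sigma_n^2}\Big)\P(\mu\widetilde G\in\Vc)\ge\exp\Big(-\frac C{\lambda^2t^2}\Big)\P(\mu_0\widetilde G\in\Vc).
\]

{\bf Step 3. Small balls.} Suppose that a set of probability $p_0$ for $\mu_0\widetilde G$ is covered by $n$ Borel sets $Q$ with $(Q-Q)/\sqrt2\subset\Vc$. One of them has probability at least $p_0/n$. If $G'$ is an independent copy of $G$, then $(G-G')/\sqrt2$ has the law of $G$. Hence $\P(\mu_0\widetilde G\in\Vc)\ge(p_0/n)^2$.

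For $d=2$, take the set $\{\norm\phi_{C^N}\le\varepsilon/8\}$, which has positive probability. Split it according to the value of $\Pi\phi$ into $n\lesssim\rho^{-C}$ pieces. For $d=3$, take a ball of $H^m$ of probability at least $1/2$. Up to an $H^3$-error $\rho/8$, its elements are determined by $\O(\rho^{-3/(m-3)})$ Fourier coefficients. It can thus be covered with $\log n\lesssim\rho^{-4/(m-3)}$, and we choose $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
For the lower bound, apply Proposition \ref{prop:tail} with $t=T/\lambda$, with $\max(1,T)K$ in place of $K$, and with a slightly larger $\delta$. Conservation of the mass and of the energy $\frac12\int(|\nabla u|^2+|u|^4)$, together with translation invariance, yields
\[
\E|u_\lambda(t,x)|^2=\lambda^2\sigma^2,\qquad\E|u_\lambda(t,x)|^4\le2\lambda^4\sigma^4+\lambda^2\,\E|\nabla G(x)|^2 .
\]
This gives the upper bound, tightness and the claims on the moments of $\nu$. The lower bound passes to the limit because $\{|y|\ge K\}$ is closed.
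\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Since $2/(1+\delta_*)=4(\sqrt2-1)$, we may choose $\delta<\delta_*$ with $2/(1+\delta)<\theta$. Let $t_z=z^{-1/(1+\delta)}$. For $t\in[t_z/2,t_z]$ and $z$ large, Proposition \ref{prop:tail} with $K=t^{-\delta}$ gives $\P(|u_\lambda(t,x)|\ge z)\ge\exp(-Cz^{2/(1+\delta)})$. Integration in $t$ proves \eqref{eq:fixed}.

If $d=2$, then $\norm{u_\lambda(t)}_{L^q}\lesssim\sqrt q\,\norm{u_\lambda(t)}_{H^1}\lesssim_\lambda\sqrt q\,(1+\norm G_{H^1}^2)$ for all $q\ge2$, by the conservation laws. Since $\E\norm G_{H^1}^{2q}\le(Cq)^q$, we obtain $(\E|u_\lambda(t,x)|^q)^{1/q}\lesssim_\lambda q^{3/2}$. Markov's inequality with $q\sim z^{2/3}$ concludes the proof.
\end{proof}

\section{Analysis of the imploding flow}\label{sec:flow}

In this section we study \eqref{eq:gren} on $\R^2$ with $h=0$. Kidder's solution takes the form
\[
Z^\circ(t,x)=\frac1{1-t^2}\big(p\,(x_1+ix_2),\ -t\,x\big).
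\]
Fix a smooth nondecreasing function $\chi_0$ with $\chi_0(y)=e^y$ for $y\le-1$ and $\chi_0(y)=1/2$ for $y\ge0$. For a large even integer $\alpha$, we take the datum
\begin{equation}\label{eq:datum}
a(0,x)=(x_1+ix_2)\,P_0(\log r),\qquad v(0,x)=0,\qquad P_0(\zeta)=p\exp\Big(-2\int_{-\infty}^\zeta\chi_0(\alpha y)\,dy\Big).
\end{equation}
It is smooth, because $P_0(\log r)=p\exp(-2r^\alpha/\alpha)$ near the origin. For $r\ge1$ it equals the stationary solution $(c_\infty e^{i\varphi},0)$, where $c_\infty=P_0(0)<1$. By finite propagation speed, the solution is stationary for $r\ge1+c_\infty t$.

\subsection{Change of variables}

By uniqueness, the solution keeps the symmetries of the datum. We write it as
\begin{equation}\label{eq:lens}
a=\frac{r\,P(s,\zeta)}{1-t^2}\,e^{i\varphi},\qquad v=\frac{r\,(U(s,\zeta)-t)}{1-t^2}\,e_r,\qquad t=\tanh s,\qquad\zeta=\log\frac r{\sqrt{1-t^2}},
\end{equation}
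with $P>0$. Since $\pa_t+v\cdot\nabla=(1-t^2)^{-1}(\pa_s+U\pa_\zeta)$ on radial functions, the equations become
\begin{equation}\label{eq:UP}
P_s+UP_\zeta+\tfrac12PU_\zeta+2UP=0,\qquad U_s+UU_\zeta+2PP_\zeta=1-U^2-2P^2 .
\end{equation}
Kidder's solution is the equilibrium $(U,P)=(0,p)$. With $D_\pm=\pa_s+(U\pm P)\pa_\zeta$, the Riemann invariants satisfy
\begin{equation}\label{eq:riem}
D_\pm(U\pm2P)=1-U^2-2P^2\mp4UP .
\end{equation}
We call the integral curves of $D_\pm$ the $\pm$characteristics. Define $w$ and $\omega$ by $(U-2P)_\zeta=4Pw$ and $(U+2P)_\zeta=-4P\omega$, so that
\begin{equation}\label{eq:grad}
P_\zeta=-P(w+\omega),\qquad U_\zeta=2P(w-\omega).
\end{equation}
From \eqref{eq:UP} we get
\begin{equation}\label{eq:DP}
D_+P=-2P(U+Pw),\qquad D_-P=-2P(U-P\omega).
\end{equation}
Differentiating \eqref{eq:riem} in $\zeta$ and using \eqref{eq:grad}--\eqref{eq:DP}, the terms containing $U$ cancel and we find
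\begin{equation}\label{eq:wom}
D_-w=P\big[3w(1-w)-\omega(1+w)\big],\qquad D_+\omega=P\big[w(1+\omega)-3\omega(1-\omega)\big].
\end{equation}
At $s=0$ we have $w=\omega=\chi_0(\alpha\zeta)$. In the stationary region, $U=t$ and $w=\omega=1/2$.

Let $\vartheta=\alpha+3-\sqrt{(\alpha+3)^2-1}\in(0,1/\alpha)$, and set
\begin{equation}\label{eq:k}
k=p\Big(1+\frac{3-\vartheta}\alpha\Big),\qquad\eta=\zeta+ks,\qquad E=e^{\alpha\eta}.
\end{equation}
The linearization of \eqref{eq:wom} at Kidder's solution is $(\pa_s-p\pa_\zeta)w=p(3w-\omega)$, $(\pa_s+p\pa_\zeta)\omega=p(w-3\omega)$. Its solution with data $w=\omega=e^{\alpha\zeta}$ is
\begin{equation}\label{eq:lin}
w^\ell=E\,\frac{1+\vartheta e^{-2\alpha ks}}{1+\vartheta},\qquad\omega^\ell=E\,\frac{\vartheta+e^{-2\alpha ks}}{1+\vartheta}.
\end{equation}
Note that $E/2\le w^\ell\le E$ and $0<\omega^\ell\le E$. Thus the solution leaves the equilibrium along a front of speed $k$, slightly above the sound speed $p$.

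\begin{prop}\label{prop:flow}
There are absolute constants $\gamma\in(0,1)$ and $C_*$ such that, for every sufficiently large even $\alpha$, the solution with datum \eqref{eq:datum} is smooth on $[0,1)\times\R^2$ and satisfies:
\begin{enumerate}[(i)]
\item $U\ge0$, $P\le p$ and $|\nabla Z|\le C_*/(1-t)$;
\item $P\ge2/3$ for $\eta\le\eta_0$, where $\eta_0<0$ depends only on $\alpha$;
\item with constants depending on $\alpha$ and $j\ge1$,
\[
|U|+|P-p|\lesssim e^{\alpha\eta},\qquad|U-t|+P\lesssim e^{-\gamma\eta},\qquad|\pa_\zeta^jU|+|\pa_\zeta^jP|\lesssim\min(e^{\alpha\eta},e^{-\gamma\eta}).
\]
\end{enumerate}
\end{prop}

We work on the interval of existence of the smooth solution. In the next two lemmas, implicit constants do not depend on $\alpha$.

\subsection{The inner region}

\begin{lem}\label{lem:inner}
There is an absolute constant $E_0\in(0,1/30)$ such that, for $\alpha$ large, in the region $\eta\le\eta_0:=\alpha^{-1}\log E_0$ we have
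\[
|w-w^\ell|\lesssim E^2,\qquad|\omega-\omega^\ell|\lesssim E^2/\alpha,\qquad|U|+|P-p|\lesssim E/\alpha,
\]
as well as $w\ge E/4$ and $\omega\le2E$.
\end{lem}

\begin{proof}
Let $\tilde w=w-w^\ell$ and $\tilde\omega=\omega-\omega^\ell$. Both vanish at $s=0$ in this region.

As $\zeta\to-\infty$, $U$ and $P$ have Taylor expansions in $e^{2\zeta}$, because $Z$ is smooth at the origin. By \eqref{eq:UP}, the constant term stays equal to $(0,p)$, and each further coefficient solves a linear ODE forced by products of lower ones. Only powers of $e^{\alpha\zeta}$ are present at $s=0$, so the same is true for all $s$. The coefficient of $e^{\alpha\zeta}$ solves the linearized equation. Hence $\hat w=\tilde w/E^2$ and $\hat\omega=\tilde\omega/E^2$ are bounded on compact time intervals.

We may therefore run a continuity argument under the assumption $|\tilde w|+|\tilde\omega|\le E/4$. Integrating \eqref{eq:grad} from $-\infty$ gives $|U|+|P-p|\lesssim E/\alpha$. Since $\pa_\zeta w^\ell=\alpha w^\ell$ and $\pa_\zeta\omega^\ell=\alpha\omega^\ell$, \eqref{eq:wom} yields
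\begin{equation}\label{eq:err}
D_-\tilde w=P(3\tilde w-\tilde\omega)+\O(E^2),\qquad D_+\tilde\omega=P(\tilde w-3\tilde\omega)+\O(E^2).
\end{equation}
Moreover $\alpha D_-\eta=\alpha(k+U-P)=(3-\vartheta)p+\O(E)$. If $E_0$ is small and $\alpha$ is large, then $D_\pm\eta>0$, so backward characteristics stay in the region. In addition,
\[
D_-\hat w=-\kappa_-\hat w-P\hat\omega+\O(1),\qquad D_+\hat\omega=-\kappa_+\hat\omega+P\hat w+\O(1),
\]
where $\kappa_-=2\alpha D_-\eta-3P\ge2p$ and $\kappa_+=2\alpha D_+\eta+3P\ge2\alpha$. Integration along characteristics gives
\[
\sup|\hat w|\le\sup|\hat\omega|+C,\qquad\sup|\hat\omega|\le(\sup|\hat w|+C)/\alpha .
\]
Thus $\hat w=\O(1)$ and $\hat\omega=\O(1/\alpha)$. For $E_0$ small this improves the assumption to $|\tilde w|+|\tilde\omega|\le E/8$, and all the claims follow.
\end{proof}

\subsection{The outer region}

From now on $E_0$ is fixed, so that $\eta_0=\O(1/\alpha)$. The next lemma rules out shocks.

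\begin{lem}\label{lem:outer}
For $\alpha$ large, we have everywhere
\[
0\le w\le1,\qquad0\le\omega\le0.51,\qquad0\le U\le\sqrt2,\qquad P\le p .
\]
Moreover, $w\ge\gamma:=E_0/8$ for $\eta\ge\eta_0$.
\end{lem}

\begin{proof}
We assume that $w\ge0$ and $\omega\le1$ up to some time, and we prove the stated bounds up to that time. This suffices by continuity: Lemma \ref{lem:inner} covers $\eta\le\eta_0$, and the non-stationary part of $\{\eta\ge\eta_0\}$ is compact for bounded $s$.

{\bf Step 1. Signs.} By \eqref{eq:wom}, $w\ge0$ implies $\omega\ge0$, which in turn implies $w\le1$. Hence $P$ and $U+2P$ are nonincreasing in $\zeta$, so $P\le p$ and $U\le\sqrt2$. By \eqref{eq:UP},
\[
(\pa_s+U\pa_\zeta)U=1-U^2-2P^2+2P^2(w+\omega)\ge-U^2,
\]
so $U\ge0$. In particular,
\begin{equation}\label{eq:outflow}
D_\pm\eta\ge k-p>0 .
\end{equation}

{\bf Step 2. The $+$characteristics that start at $\zeta\le\eta_0$.} Such a curve leaves the inner region with $\omega\le2E_0$ and $U+2P>1$. The last inequality persists, because the right-hand side of \eqref{eq:riem} equals $2P^2>0$ when $U+2P=1$. Therefore $U+P\ge\max(P,1-P)$ along the curve.

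Let $Q(\omega)=1-2\omega+3\omega^2\ge2/3$. Since $w,\omega\in[0,1]$ and $U\ge0$, \eqref{eq:wom} and \eqref{eq:DP} give $D_+\omega\le PwQ(\omega)$ and $-D_+P\ge2Pw(U+P)$. Hence
\[
\frac{D_+\omega}{Q(\omega)}\le\frac{-D_+P}{2\max(P,1-P)},\qquad\text{and so}\qquad\int_{2E_0}^{\omega}\frac{dy}{Q(y)}\le\int_0^p\frac{dy}{2\max(y,1-y)}=\frac34\log2<0.52 .
\]
The mean of $Q$ on $[0,1/2]$ is $3/4$. By Jensen's inequality, $\int_{2E_0}^{1/2}dy/Q\ge2/3-3E_0>0.56$. We conclude that $\omega<1/2$ on these curves.

{\bf Step 3. The $+$characteristics that start at $\xi\in[\eta_0,0]$.} These fill a strip, whose right edge $r=1+c_\infty t$ bounds the stationary region. Along that edge, $\int P\,ds=\int(c_\infty/r)\,dt\le1$. As long as the strip has width at most $1/2$ in $\zeta$, the bound $|P_\zeta|\le2P$ gives $\int P\,ds\le e$ along each of its $+$characteristics. Since
\[
D_+\log\frac{\pa\zeta}{\pa\xi}=(U+P)_\zeta=P(w-3\omega)\le P,
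\]
we get $\pa\zeta/\pa\xi\le e^e$. The width is therefore $\O(1/\alpha)$ at all times.

Along a $-$characteristic, $D_-\xi=-2P\,(\pa\zeta/\pa\xi)^{-1}$, so $\int P\,ds=\O(1/\alpha)$ over its passage through the strip. It either enters from the stationary region or starts inside the strip, in both cases with $w\le1/2$. Hence $w\le1/2+\O(1/\alpha)$ in the strip. Finally, \eqref{eq:wom} can be written as
\[
D_+(\omega-\tfrac12)=P\big[(w-\tfrac12)(1+\omega)+(\omega-\tfrac12)(3\omega-1)\big],
\]
and Gronwall's inequality gives $\omega\le1/2+\O(1/\alpha)$ in the strip. The remaining $+$characteristics lie in the stationary region. Thus $\omega\le0.51$ everywhere.

{\bf Step 4. Lower bound for $w$.} At $w=2/5$ we have $3w(1-w)-\omega(1+w)\ge0.72-0.714>0$. So once $w\ge2/5$ on a $-$characteristic, this remains true. This settles the $-$characteristics that start at $\zeta\ge0$.

Consider any other $-$characteristic, and let $s_0\ge0$ be the first time at which it lies in $\{\eta\ge\eta_0\}$. At that time $\eta\le0$ and $w\ge E_0/4$. Let $y$ solve $y'=2y(1-y)$ with $y(0)=E_0/4$, and let $s_1$ be the absolute constant with $y(s_1)=1/2$. By Lemma \ref{lem:inner} and \eqref{eq:grad},
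\[
D_-\eta\le\O(1/\alpha)+3(\eta-\eta_0).
\]
During $[s_0,s_0+s_1]$ the curve therefore stays in a layer $0\le\eta-\eta_0\le C/\alpha$. In this layer $P\ge2/3$.

Since $D_+\eta\ge k$, the backward $+$characteristic from a point of the layer reaches $\{\eta=\eta_0\}$ or $\{s=0\}$ within a time $C'/\alpha$. As $D_+\omega=\O(1)$, Lemma \ref{lem:inner} and \eqref{eq:lin} show that, in the layer,
\[
\omega\le e^{-2\alpha k(s-C'/\alpha)}+\O(1/\alpha)\qquad\text{for }s\ge C'/\alpha .
\]
Consequently $\int_{s_0}^{s_0+s_1}\omega\,ds=\O(1/\alpha)$ along our curve. From $D_-w\ge2w(1-w)-2\omega$ we obtain $w\ge y(s-s_0)-\O(1/\alpha)$ on $[s_0,s_0+s_1]$. Hence $w\ge E_0/8$ on this interval, and $w\ge2/5$ at its end.
\end{proof}

\subsection{Higher derivatives}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
By \eqref{eq:lens}, $(1-t^2)|\nabla Z|\lesssim P+|P_\zeta|+|U-t|+|U_\zeta|$. Lemma \ref{lem:outer} bounds the right-hand side by an absolute constant. The solution thus exists up to $t=1$ and satisfies (i). Lemma \ref{lem:inner} gives (ii) and the first bound in (iii). For $\eta\ge\eta_0$ we have $P_\zeta\le-\gamma P$ and $|U_\zeta|\le2P$, while $U=t$ for large $\zeta$. This gives the second bound.

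We now let constants depend on $\alpha$ and $j$. We show by induction on $j\ge0$ that $\pa_\zeta^j(\tilde w,\tilde\omega)=\O(E^2)$ when $E$ is below some threshold $E_j>0$, and that $\pa_\zeta^j(w,\omega)$ is bounded everywhere. The case $j=0$ is known.

Differentiating the equations for $\tilde w$ and $\tilde\omega$, we see that $\pa_\zeta^j(\tilde w,\tilde\omega)$ solves \eqref{eq:err} with additional terms $\O(E)|\pa_\zeta^j(\tilde w,\tilde\omega)|$. For $E\le E_j$ small, the argument of Lemma \ref{lem:inner} applies again. For $E\ge E_j$, differentiating \eqref{eq:wom} gives
\[
|D_-\pa_\zeta^jw|+|D_+\pa_\zeta^j\omega|\lesssim P\,\big(1+|\pa_\zeta^jw|+|\pa_\zeta^j\omega|\big).
\]
By \eqref{eq:outflow}, we can use $\eta$ as the parameter on both families of characteristics. Since $P\lesssim e^{-\gamma\eta}$, Gronwall's inequality in $\eta$ gives a uniform bound. This closes the induction, and \eqref{eq:grad} yields the last bound in (iii).
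\end{proof}

Finally, we place the solution on a torus. Choose a smooth function supported in $\{r<2\}$ and equal to $c_\infty e^{i\varphi}$ for $1/4\le r\le1$. Let $Z^1$ be the solution with this amplitude and zero initial velocity. On a short interval $[0,t_1]$, it is smooth, supported in $\{r\le2\}$, and stationary near $r=1/2$. Fix $R\ge\max(8,1/t_1)$. Define $\Zr$ to be the solution of Proposition \ref{prop:flow} for $r\le R/2$, and $Z^1(t/R,x/R)$ for $r\ge R/2$. This is a smooth solution on $[0,1)\times\T_R^2$, and all its derivatives are bounded in $\{r\ge2\}$. We write $\Zr(0)=(\ar_0,0)$.

\section{Asymptotic expansion near the implosion}\label{sec:expansion}

In this section constants may depend on $\alpha$ unless they are called absolute. They never depend on $t$, $h$ or $a_0\in\Sc$. Let
\[
\tau=1-t,\qquad b=\frac{1+k}2<1,\qquad L(t)=\sqrt{1-t^2}\,e^{-ks}\sim\tau^b .
\]
Let $\varrho$ be a function on $\T_R^2$, smooth away from $0$, that equals $r$ for $r\le3$ and is at least $3$ elsewhere. We set $\eta=\log(\varrho/L)$, which agrees with \eqref{eq:k} for $r\le3$. Define
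\[
[Y]_m=\sum_{|\beta|\le m}\varrho^{|\beta|-1}|\pa^\beta Y|,\qquad\fm=\frac{\min(1,e^{-\gamma\eta})}\tau,\qquad\fn=\frac{\min(e^{\alpha\eta},e^{-\gamma\eta})}\tau .
\]
For $r\ge1$ we have $\eta\ge0$ and $\fm=\fn\sim\tau^{\gamma b-1}$, which is integrable in time. By Proposition \ref{prop:flow},
\begin{equation}\label{eq:ref}
[\Zr]_m\lesssim_m\fm\quad\text{everywhere},\qquad[\Zr-Z^\circ]_m\lesssim_m\fn\quad\text{for }\eta\le0 .
\end{equation}

\subsection{A weighted estimate}

We commute the equation with the generators of its scaling and rotation symmetries,
\[
X_1Z=(x\cdot\nabla-1)Z,\qquad X_2(a,v)=(\pa_\varphi a-ia,\ \pa_\varphi v-v^\perp),\qquad v^\perp=(-v_2,v_1).
\]
Both satisfy $XB(Z,Z')=B(XZ,Z')+B(Z,XZ')$, and both annihilate $Z^\circ$. We multiply them by a cutoff that equals $1$ for $r\le2$ and vanishes for $r\ge3$. We also let $X_3,X_4$ be $\pa_1,\pa_2$ multiplied by a cutoff that vanishes for $r\le1$ and equals $1$ for $r\ge2$. The Leibniz rule then holds for all four operators, up to bilinear terms of first order with smooth coefficients supported in $\{r\ge1\}$. For words $I$ in these operators,
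\begin{equation}\label{eq:X}
\varrho^{-1}\sum_{|I|\le m}|X^IY|\sim[Y]_m,\qquad[X^I\Zr]_m\lesssim\fn\quad\text{if }|I|\ge1 .
\end{equation}

For $q\ge0$ and a large constant $C_1=C_1(m)$, let
\[
\Gamma_q=\exp\Big(q\max(-\eta,0)+C_1\int_\eta^\infty\min(e^{\alpha y},e^{-\gamma y})\,dy\Big)\sim\max(1,e^{-q\eta}),
\]
and define the time-dependent norm
\[
\norm Y_{m,q}^2=\sum_{|I|\le m}\int_{\T_R^2}\Gamma_q^2\,|X^IY|^2\,\frac{dx}{\varrho^4}\sim\int_{\T_R^2}\Gamma_q^2\,[Y]_m^2\,\frac{dx}{\varrho^2}.
\]
Sobolev's inequality on dyadic annuli gives the first of the following bounds. The other two follow from it and from $\Gamma_q\varrho^{-2}\lesssim L^{-2}\Gamma_{q+2}$:
\begin{equation}\label{eq:calc}
\begin{gathered}
\Gamma_q[Y]_{m-2}\lesssim\norm Y_{m,q},\qquad\norm{B(Y,Y')}_{m,q}\lesssim\norm Y_{m,q}\norm{Y'}_{m+3,0},\\
\norm{DY}_{m,q}\lesssim L^{-2}\norm Y_{m+2,q+2}.
\end{gathered}
\end{equation}

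\begin{lem}\label{lem:energy}
Let $m\ge8$, $q\ge0$ and $\norm{V(t)}_{m,0}\lesssim1$. Let $Y$ be a smooth solution to
\[
\pa_tY+B(\Zr+V,Y)+B(Y,\Zr)=F
\]
with $Y=\O(r^{q+2})$ at the origin, locally uniformly in $t$. If $C_1$ is large enough, then
\[
\frac d{dt}\norm Y_{m,q}\le\Big(\frac{\nu_q}{1-t^2}+C\tau^{\gamma b-1}\Big)\norm Y_{m,q}+\norm F_{m,q},\qquad\nu_q=\max\big(0,\ 2+3p-q(k-p)\big).
\]
\end{lem}

\begin{proof}
For $|I|\le m$, the function $Y_I=X^IY$ solves the same equation with source $X^IF$ plus commutators. By \eqref{eq:ref} and \eqref{eq:X}, the commutators involving $\Zr$ are bounded pointwise by $C\fn\varrho[Y]_m$. Those involving $V$ are bounded by terms $\varrho[V]_i[Y]_j$ with $i,j\le m$ and $i+j\le m+1$. One of $i,j$ is at most $m-2$, so by \eqref{eq:calc} these contribute $\O(\norm Y_{m,q}^2)$ to the energy identity.

Let $\Phi=\Gamma_q^2\varrho^{-4}$ and $Z=\Zr+V$. Apart from the source and the commutators, $\frac d{dt}\int\Phi|Y_I|^2$ equals
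\begin{equation}\label{eq:id}
\int\Phi\Big[\big\langle(\pa_t\log\Phi+A_j(Z)\pa_j\log\Phi)Y_I,Y_I\big\rangle+\big\langle\pa_jA_j(Z)Y_I,Y_I\big\rangle-2\big\langle B(Y_I,\Zr),Y_I\big\rangle\Big]dx .
\end{equation}
There is no boundary term at the origin, by the assumption on $Y$. Since $[V]_1\lesssim1$, the contribution of $V$ to the bracket is $\O(|Y_I|^2)$, and we may replace $Z$ by $\Zr$. For $r\ge3$ the bracket is $\O(\tau^{\gamma b-1})|Y_I|^2$.

For $r\le3$, \eqref{eq:speed} and Proposition \ref{prop:flow}(i) give the matrix inequalities
\begin{equation}\label{eq:out2}
A_j(\Zr)\pa_j\log r\ge-\frac{t+p}{1-t^2},\qquad\pa_t\eta+A_j(\Zr)\pa_j\eta\ge\frac{k-p}{1-t^2},
\end{equation}
where we used $\pa_t\eta=(t+k)/(1-t^2)$. The factor of $\Gamma_q$ containing $C_1$ therefore contributes at most $-C_1(k-p)\fn|Y_I|^2$. For $C_1$ large, this absorbs every term of size $\O(\fn)$, including the commutators. In the region $\eta\ge0$ we have $\fm=\fn$, and all remaining terms are of this size.

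In the region $\eta<0$, we may replace $\Zr$ by $Z^\circ$ in the last two terms of \eqref{eq:id}, up to an error $\O(\fn)$. Write $Y_I=(a',v')$ and identify $v'$ with $v_1'+iv_2'$. Then
\begin{align*}
(1-t^2)\big\langle\pa_jA_j(Z^\circ)Y_I,Y_I\big\rangle&=-2t|Y_I|^2+4p\re(a'\overline{v'}),\\
(1-t^2)\big\langle B(Y_I,Z^\circ),Y_I\big\rangle&=-t|Y_I|^2+6p\re(a'\overline{v'}).
\end{align*}
Since $|Y_I|^2\ge4|a'||v'|$, these two terms of \eqref{eq:id} add up to at most $2p|Y_I|^2/(1-t^2)$. By \eqref{eq:out2}, the factors $\varrho^{-4}$ and $e^{-2q\eta}$ of $\Phi$ contribute at most $(4(t+p)-2q(k-p))|Y_I|^2/(1-t^2)$. The total is at most $2\nu_q|Y_I|^2/(1-t^2)$.
\end{proof}

Since $\alpha(k-p)=(3-\vartheta)p$, for large $\alpha$ we have
\begin{equation}\label{eq:nu}
\nu_{3\alpha}=0,\qquad\nu_q<3.1<2(1+k)\quad\text{for }q\ge\alpha/2 .
\end{equation}
Note also that $\exp\big(\int_0^t\nu\,(1-y^2)^{-1}dy\big)\sim\tau^{-\nu/2}$.

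\subsection{Stability of the implosion}

Let $J\ge1$ be an integer, to be chosen later, and assume $\alpha\ge4J+20$. We set $N=4\alpha$ and $m_j=3(J-j)+8$ for $0\le j\le J$.

\begin{prop}\label{prop:stable}
If $\varepsilon$ is small, then for every $a_0\in\Sc$ the solution $Z_0$ to \eqref{eq:gren} with $h=0$ and datum $(a_0,0)$ is smooth on $[0,1)\times\T_R^2$. The difference $V=Z_0-\Zr$ is $\O(r^N)$ at the origin and satisfies $\norm{V(t)}_{m_0,3\alpha}\lesssim\varepsilon$ for all $t<1$.
\end{prop}

\begin{proof}
The value $Z_0(t,0)$ solves a linear homogeneous ODE with zero datum, so it vanishes. Hence $A_j(Z_0)$ vanishes at the origin, and the Taylor coefficients of $Z_0$ of degree less than $N$ solve a closed system of ODEs. The same system governs those of $\Zr$. By uniqueness, $V=\O(r^N)$.

Since $N\ge\max(m_0,3\alpha+2)$, Taylor's formula gives $\norm{V(0)}_{m_0,3\alpha}\lesssim\varepsilon$. As long as $\norm V_{m_0,3\alpha}\le1$, Lemma \ref{lem:energy} applies with $Y=V$ and $F=0$. By \eqref{eq:nu}, it gives $\norm V_{m_0,3\alpha}\lesssim\varepsilon$. This closes the continuity argument. It also bounds $V$ and $\nabla V$, so the solution continues up to $t=1$.
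\end{proof}

In particular $|V|\lesssim\varepsilon\varrho$, so all these flows start from rest and reach amplitude $\sim\tau^{b-1}\to\infty$ at $r\sim L$.

\subsection{Dispersive corrections}

For $1\le j\le J$, let $Z_j$ solve the linear symmetric hyperbolic system
\begin{equation}\label{eq:corr}
\pa_tZ_j+B(Z_0,Z_j)+B(Z_j,Z_0)=F_j:=DZ_{j-1}-\sum_{0<i<j}B(Z_i,Z_{j-i}),\qquad Z_j(0)=0 .
\end{equation}

\begin{lem}\label{lem:corr}
Let $q_j=\alpha-1-2j$. Then $\norm{Z_j(t)}_{m_j,q_j}\lesssim\tau^{-1-kj}$ for $1\le j\le J$.
\end{lem}

\begin{proof}
Since $Z^\circ$ is linear in $x$, we have $DZ^\circ=0$. Thus $DZ_0=\O(r^{\alpha-1})$ at the origin. As before, the Taylor coefficients of $Z_j$ solve closed linear ODEs, so $Z_j$ vanishes to the same order as $F_j$. By induction, $Z_j=\O(r^{q_j+2})$.

By \eqref{eq:ref}, $[D\Zr]_m\lesssim\tau^{-1}L^{-2}\min(e^{(\alpha-2)\eta},e^{-2\eta})$. Recall that $L^{-2}\sim\tau^{-1-k}$. Together with \eqref{eq:calc} and Proposition \ref{prop:stable}, this gives $\norm{F_1}_{m_1,q_1}\lesssim\tau^{-2-k}$. For $j\ge2$, \eqref{eq:calc} and the induction hypothesis give $\norm{F_j}_{m_j,q_j}\lesssim\tau^{-2-kj}$.

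Apply Lemma \ref{lem:energy} with $F=F_j-B(Z_j,V)$, noting that $\norm{B(Z_j,V)}_{m_j,q_j}\lesssim\norm{Z_j}_{m_j,q_j}$. Since $q_j\ge\alpha/2$, \eqref{eq:nu} shows that $\nu:=\nu_{q_j}<2(1+kj)$. Therefore
\[
\norm{Z_j(t)}_{m_j,q_j}\lesssim\tau^{-\nu/2}\int_\tau^1y^{\nu/2-2-kj}\,dy\lesssim\tau^{-1-kj}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:det}}

\begin{proof}[\unskip\nopunct]
{\bf Step 1. Parameters.} Since $\delta<\delta_*=(1-p)/(2p)$, we can fix $\kappa\in(0,1)$ with $(1-p)/(2\delta)>p+\kappa$. Let $M$ be the absolute constant found in Step 3, and choose $J$ with $\kappa J\ge M+6$. Then take $\alpha$ so large that all previous results apply and
\begin{equation}\label{eq:param}
\frac{1-b}\delta=\frac{1-k}{2\delta}>k+\kappa .
\end{equation}
Let $\tau_*>0$ be small and $t_*=1-\tau_*$. Suppose that, for some $a_0\in\Sc$,
\begin{equation}\label{eq:hyp}
h\le\tau_*^{k+\kappa},\qquad\norm{\psi(0)-a_0}_{H^3}\le\tau_*^{M+4}.
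\end{equation}

{\bf Step 2. The approximate solution.} Let $\Za=\sum_{j=0}^Jh^jZ_j$. If $d=3$, we extend it independently of $x_3$, with $v_3=0$. By \eqref{eq:corr}, its error in \eqref{eq:gren} is
\[
\mathcal R=\sum_{\substack{1\le i,j\le J\\ i+j>J}}h^{i+j}B(Z_i,Z_j)-h^{J+1}DZ_J .
\]
Lemma \ref{lem:corr} and \eqref{eq:calc} give $[Z_j]_5\lesssim\tau^{-1-kj}\min(1,\varrho/L)^5$ for $j\ge1$. On $[0,t_*]$ we have $h\tau^{-k}\le\tau_*^\kappa\le\tau^\kappa$ and $\tau\lesssim L$. Using also Proposition \ref{prop:flow}(i), \eqref{eq:ref} and Proposition \ref{prop:stable}, we obtain on this interval
\begin{equation}\label{eq:app}
\begin{gathered}
|\Za-\Zr|\lesssim\varrho\,\tau^{\kappa-1},\qquad|\nabla\Za|\le C_*\tau^{-1}+C\tau^{\kappa-1},\\
|\pa^\beta\Za|\lesssim\tau^{-1}L^{1-|\beta|}\quad(2\le|\beta|\le4),\qquad\tau^{|\beta|}|\pa^\beta\mathcal R|\lesssim\tau_*^{\kappa J-2}\quad(|\beta|\le3).
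\end{gathered}
\end{equation}

{\bf Step 3. The remainder.} Let $Z=(a,v)$ solve \eqref{eq:gren}. The difference $Y=Z-\Za$ satisfies
\[
\pa_tY+B(\Za,Y)+B(Y,\Za)+B(Y,Y)=hDY-\mathcal R .
\]
We estimate $\tn Y^2=\sum_{|\beta|\le3}\tau^{2|\beta|}\norm{\pa^\beta Y}_{L^2(\T_R^d)}^2$ under the assumption $\norm Y_{W^{1,\infty}}\le1$. The dispersive term drops out, and the weights decrease in time. By the standard Moser estimate, $B(Y,Y)$ contributes $\O(\norm{\nabla Y}_{L^\infty})\tn Y^2$.

The terms with exactly one derivative on $\Za$ are bounded by an absolute constant times $\norm{\nabla\Za}_{L^\infty}\tn Y^2$. A term with $n\ge2$ derivatives on $\Za$ carries the factor
\[
\tau^{n-1}\norm{\nabla^n\Za}_{L^\infty}\lesssim\tau^{-1}(\tau/L)^{n-1}\lesssim\tau^{-b}.
\]
Since $C_*$ is absolute, there is an absolute constant $M$, independent of $\alpha$ and $J$, such that
\[
\frac d{dt}\tn Y\le\Big(\frac M\tau+C\tau^{\kappa-1}+C\tau^{-b}\Big)\tn Y+C\tau_*^{\kappa J-2}.
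\]
The last two coefficients are integrable on $[0,1)$. By \eqref{eq:hyp} and the choice of $J$, we get $\tn Y\lesssim\tau_*^{-M}\tau_*^{M+4}=\tau_*^4$. As $d\le3$, Sobolev's inequality gives $\norm Y_{W^{1,\infty}}\lesssim\tau_*$. For small $\tau_*$ this improves the assumption, so $Z$ exists on $[0,t_*]$ and the bound holds there.

{\bf Step 4. Conclusion.} At time $t_*$, consider the annulus $\eta_0-1\le\eta\le\eta_0$, multiplied by the $x_3$-circle if $d=3$. On it $r\sim\tau_*^b$, and its measure is $\sim\tau_*^{2b}$. By \eqref{eq:lens} and Proposition \ref{prop:flow}(ii), the amplitude of $\Zr$ is at least $r/(3\tau_*)$ there. By \eqref{eq:app} and Step 3, for small $\tau_*$,
\[
|\psi(t_*)|=|a(t_*)|\ge\frac r{3\tau_*}-Cr\tau_*^{\kappa-1}-C\tau_*\ge c_1\tau_*^{b-1}
\]
on this set, for some $c_1>0$.

Given a large $K$, define $\tau_*$ by $c_1\tau_*^{b-1}=K$ and let $t_K=t_*$. By \eqref{eq:param}, the condition $h\le K^{-1/\delta}$ implies the first inequality in \eqref{eq:hyp} when $K\ge K_0$ is large. For $C_0$ large, $K^{-C_0}$ is smaller than both $\tau_*^{M+4}$ and the measure of the annulus. This proves the theorem.
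\end{proof}

\end{document}
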